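# GOE statistics and delocalization for Erdős–Rényi graphs of bounded average degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d$ be a large constant. We prove that the local eigenvalue statistics of the Erdős–Rényi graph $\mathbb G(N,d/N)$ converge to those of the Gaussian Orthogonal Ensemble (GOE) at almost every fixed energy in the bulk. This confirms, for large $d$, a prediction of Mirlin and Fyodorov. We also prove that most eigenvectors satisfy $\|u\|_\infty\le N^{-1/2+130/d}$. Bulk universality was previously known for $d\ge(\log N)^{2+\varepsilon}$, and delocalization of this strength for $d\gg\sqrt{\log N}$.

## 1. Introduction

Let $A$ be the adjacency matrix of $\mathbb G(N,p)$, where $Np\to d$ and $d$ is fixed. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H=A/\sqrt d$. Their empirical measure converges weakly in probability to a deterministic measure $\mu_d$ [KSV, BL], whose Stieltjes transform we denote by $m_d$. Mirlin and Fyodorov [MF] predicted in 1991 that such matrices have GOE local statistics once $d$ exceeds a finite threshold.

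This cannot hold at every energy. Each finite tree occurs as a component of order $N$ times, and the eigenvalues of trees are dense in $\mathbb R$ [S]. So a dense set of energies carries localized eigenvectors with macroscopic multiplicity. We exclude energies that are too well approximated by these.

Let $\mathcal S_n$ be the set of numbers $\lambda/\sqrt d$, where $\lambda$ is an adjacency eigenvalue of a connected graph with $v\le n$ vertices and at most $v+3$ edges. There are at most $4^v$ unlabelled trees on $v$ vertices, so $|\mathcal S_n|\le n^{10}4^n$. Put
$$\delta_n(E)=\min\{1,\operatorname{dist}(E,\mathcal S_n)\},$$
and call $E$ **nonresonant** if $\inf_n d^n\delta_n(E)>0$. For $d\ge5$, Lebesgue-almost every $E$ is nonresonant, by Borel–Cantelli.

### Results

Fix $\kappa\in(0,1)$ and let $I=[-2+\kappa,2-\kappa]$. There is a constant $d_0(\kappa)$ such that both theorems below hold for every fixed $d\ge d_0(\kappa)$.

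**Theorem 1 (bulk universality).** *Let $E$ be nonresonant with $|E|<2-\kappa$. Then $\rho_d(E)=\pi^{-1}\lim_{\eta\downarrow0}\operatorname{Im}m_d(E+i\eta)$ exists in $(0,\infty)$, and*
$$\sum_i\delta_{N\rho_d(E)(\lambda_i-E)}\ \Longrightarrow\ \mathrm{Sine}_1$$
*in distribution for the vague topology. Here $\mathrm{Sine}_1$ is the GOE bulk process of intensity one.*

**Theorem 2 (delocalization).** *There are deterministic sets $\mathcal E_N$ of Lebesgue measure $O(N^{-10/d})$ such that, with probability $1-O(N^{-2})$, every unit eigenvector $u$ of $H$ with eigenvalue in $I\setminus\mathcal E_N$ satisfies*
$$\|u\|_\infty\le N^{-1/2+130/d},$$
*and the number of such eigenvalues is at least $N\big(\int_I\rho_{\rm sc}-C_\kappa d^{-1/2}\big)$. Here $\rho_{\rm sc}$ is the semicircle density.*

We do not determine the optimal $d_0$, and we do not treat the spectral edges.

### Previous results

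Bulk universality for $\mathbb G(N,p)$ was proved for $Np\gg N^{2/3}$ by Erdős, Knowles, Yau and Yin [EKYY], and for $Np\ge N^\varepsilon$ by Huang, Landon and Yau [HLY]. The best previous result is that of Henheik and Knowles [HK], for $Np\ge(\log N)^{2+\varepsilon}$. It uses the loop equations of Bourgade and Huang [BH].

The bound $\|u\|_\infty\le N^{-1/2+o(1)}$ was proved for $Np\ge C\log N$ by He, Knowles and Marcozzi [HKM]. Alt, Ducatez and Knowles [ADK] extended it to $Np\gg\sqrt{\log N}$, in the bulk away from zero.

For fixed $d>1$, the measure $\mu_d$ has a continuous part [BSV]. For large $d$, Arras and Bordenave [AB] showed that it has an absolutely continuous part. These results send $N\to\infty$ before refining the spectral scale.

Bulk universality at fixed degree was recently proved for random *regular* graphs [O1, HHW], also with weak diagonal disorder [O2]. Those models have no degree fluctuations, pendant trees or dense set of atoms.

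### Method

We start from the key idea of [HKM]. Their $L^r$ bounds for forms in sparse random vectors have the prefactor $r/(1+\log_+(\psi/\gamma))$ in place of $r$, where $\psi$ and $\gamma$ are the normalized $\ell^\infty$ and $\ell^2$ sizes of the coefficients. For resolvent coefficients, the Ward identity makes $\psi/\gamma$ a power of $N$, so the prefactor stays bounded for $r\asymp\log N$. In other words, outside an event of probability $N^{-D}$, a sparse vector meets only boundedly many large coefficients.

At bounded degree, boundedly many terms are not negligible in size. We use the same mechanism to bound a *rank* instead (Lemma 3.1). With the nonresonance condition, this gives moment bounds for the resolvent down to scale $N^{-1+\omega}$. It is essential that $d_0$ does not depend on $\omega$.

We then show that the graph contains polynomially many trees of logarithmic size that act, near $E$, as edges of polynomially small weight. Their joint effect is that of a small GOE component, to which the theorem of Landon, Sosoe and Yau [LSY] applies.

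Replacing small matrix entries by a Gaussian component is an idea used for Lévy matrices in [ALY]; here the small entries must first be constructed. The use of hyperbolic distance in Section 4 is in the spirit of [FHS, AB].

### Conventions

Throughout, $d\ge d_0(\kappa)$ and $N$ is large in terms of all fixed parameters. Constants $C_\kappa$ depend only on $\kappa$. Constants $c,C$ may depend on all fixed parameters, but not on $N$ or $n$. The estimates hold along any sequence with $N\to\infty$ and $Np\to d$. *Overwhelming probability* means probability $1-O(N^{-D})$ for every $D$.

## 2. A local law for most vertices

Write $G=(H-z)^{-1}$, $\eta=\operatorname{Im}z$ and $s=N^{-1}\operatorname{tr}G$. For fixed $\omega\in(0,1)$ let
$$\mathcal D_\omega=\{z:\ \operatorname{Re}z\in I,\ N^{-1+\omega}\le\eta\le10\}.$$
Let $G^{(T)}$ be the resolvent with the vertex set $T$ removed, extended by zero, and let $s^{(T)}=N^{-1}\operatorname{tr}G^{(T)}$. The Ward identity $\sum_y|G_{xy}|^2=\operatorname{Im}G_{xx}/\eta$ and the identity $G_{yy}-G^{(x)}_{yy}=G_{xy}^2/G_{xx}$ give
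$$\sum_y|G_{yy}-G_{yy}^{(T)}|\le |T|/\eta.\tag{2.1}$$

**Lemma 2.1.** *Let $G'$ be the resolvent at $z$ of a deterministic real symmetric matrix of size at most $N$. Let $X$ have independent Bernoulli$(p)$ entries. Put $h=X/\sqrt d$ and $\Sigma=d^{-1}\sum_yX_yG'_{yy}$. Then*
$$|h^{\mathsf T}G'h-\Sigma|\le(1+\operatorname{Im}\Sigma)\,Y,\qquad\text{where } Y\ge0,\quad\mathbb EY\le (Np)^2(N\eta)^{-1/2}.$$

*Proof.* Take $Y=\sum_{y\ne y'}X_yX_{y'}|G'_{yy'}|/(1+\operatorname{Im}G'_{yy})$. If $X_y=1$, then $1+\operatorname{Im}G'_{yy}\le d(1+\operatorname{Im}\Sigma)$, which gives the first bound. The second follows from $\sum_{y'}|G'_{yy'}|\le(N\operatorname{Im}G'_{yy}/\eta)^{1/2}$. ∎

Let $\overline{\mathbb H}\subset\mathbb C$ be the closed upper half-plane. For a probability measure $\nu$ on $\overline{\mathbb H}$, let $\mathcal T_z\nu$ be the law, on the Riemann sphere, of the *output*
$$-\frac1{z+\Sigma},\qquad \Sigma=\frac1d\sum_{i=1}^{\mathcal N}g_i .$$
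Here $\mathcal N$ is Poisson$(d)$, the *inputs* $g_i$ have law $\nu$, and all these variables are independent.

Let $\mathcal W$ be the Wasserstein-1 distance for the chordal metric $|g-g'|/\sqrt{(1+|g|^2)(1+|g'|^2)}$. This metric is at most $1\wedge|g-g'|$ and is invariant under $g\mapsto-1/g$. Let $\nu(z)=N^{-1}\sum_x\delta_{G_{xx}(z)}$.

**Lemma 2.2.** *Fix $\omega,\gamma>0$. With overwhelming probability, $\mathcal W(\nu(z),\mathcal T_z\nu(z))\le\gamma$ for all $z\in\mathcal D_\omega$.*

*Proof.* This distance is $O(N^2)$-Lipschitz in $z$, and the 1-Lipschitz functions on the sphere are compact modulo constants. So it suffices to treat one $z$ and one 1-Lipschitz test function $f$.

Let $k=\lceil\log^2N\rceil$. For $N-k\le j\le N$, let $G^{[j]}$ be the resolvent of the minor on $\{1,\dots,j\}$, and let $\nu_j$ be the empirical measure of its diagonal. By (2.1), $\nu_j$ and $\nu=\nu(z)$ can be coupled so that $\mathbb E(1\wedge|g-g'|)\le k/N+k/(N\eta)$. Hence, deterministically,
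$$\mathcal W(\nu_j,\nu)+\mathcal W(\mathcal T_z\nu_j,\mathcal T_z\nu)=o(1).\tag{2.2}$$
Put $f_j=f(G^{[j]}_{jj})$. We compute $k^{-1}\sum_{j>N-k}f_j$ in two ways.

First expose the vertices in increasing order. Schur's formula gives $G^{[j]}_{jj}=-1/(z+h^{\mathsf T}G^{[j-1]}h)$. By Lemma 2.1, this is within chordal distance $\sqrt2\,Y$ of $-1/(z+\Sigma)$. Replacing the Bernoulli variables by Poisson variables of mean $d/(j-1)$ costs $o(1)$ in total variation. So the conditional mean of $f_j$ is $(\mathcal T_z\nu_{j-1})(f)+o(1)$, uniformly.

Next fix the graph, relabel it uniformly at random, and expose which vertices receive the labels $N,N-1,\dots$ in turn. Relabelling preserves the law of the graph. Given the labels above $j$, the measure $\nu_j$ is determined, and the vertex labelled $j$ is uniform among those remaining. So in this filtration the conditional mean of $f_j$ is $\nu_j(f)$.

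Apply Azuma's inequality in both filtrations and use (2.2). With probability $1-O(e^{-c\gamma^2k})$, the average of the $f_j$ is within $\gamma/4$ of both $(\mathcal T_z\nu)(f)$ and $\nu(f)$. ∎

Let $m=m(z)$ be the Stieltjes transform of the semicircle law, so that $m+1/m=-z$ and $|m|\le1$. Choose $c_0=c_0(\kappa)\in(0,1)$ with $\operatorname{Im}m\ge c_0$ on $I+i[0,10]$. Put
$$K=1+8/c_0,\qquad Q_z(\nu)=\int(1\wedge|g-m(z)|)\,\nu(dg).$$
Since $\operatorname{Im}G_{xx}\ge0$ and $\operatorname{Im}m\le1$, we have
$$\operatorname{Im}s\ge\operatorname{Im}m-Q_z(\nu(z)).\tag{2.3}$$
We will use repeatedly that a binomial or Poisson variable of mean at least $d/2$ is below $d/4$ with probability at most $e^{-d/16}$.

**Proposition 2.3.** *There is $C_0=C_0(\kappa)$ such that, for each fixed $\omega$, with overwhelming probability $Q_z(\nu(z))\le C_0d^{-1/2}$ for all $z\in\mathcal D_\omega$.*

*Proof.* Work on the event of Lemma 2.2 with $\gamma=d^{-2}$. By continuity in $\eta$, it suffices to prove the bound at each $z$ for which either $\eta=10$ or $Q_z(\nu)\le c_0/8$.

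In the second case, $\nu(|g-m|\le c_0/2)\ge3/4$, so $\operatorname{Im}\Sigma\ge c_0/8$ with probability at least $1-e^{-d/16}$. Thus in both cases $(\mathcal T_z\nu)(|g|>K-1)\le e^{-d/16}$, and therefore $\nu(|g|>K)\le C_\kappa d^{-2}$.

Put $a=\int g\mathbf 1_{|g|\le K}\,d\nu$ and $b=-1/(z+a)$. In both cases $\operatorname{Im}(z+a)\ge c_0/4$, so $|b|\le K-1$. Some input exceeds $K$ in modulus with probability at most $C_\kappa/d$. The contribution to $\Sigma$ of the other inputs has mean $a$ and variance at most $K^2/d$. Hence $\mathcal W(\mathcal T_z\nu,\delta_b)\le C_\kappa d^{-1/2}$, and so
$$\int(1\wedge|g-b|)\,d\nu\le C_\kappa d^{-1/2}.$$
Since $|g\mathbf 1_{|g|\le K}-b|\le2K(1\wedge|g-b|)$, we get $|a-b|\le C_\kappa d^{-1/2}$. Finally,
$$(a-m)(a-1/m)=(z+a)(a-b),\qquad\operatorname{Im}(a-1/m)\ge c_0.$$
So $|a-m|\le C_\kappa d^{-1/2}$, and the claim follows. ∎

## 3. Tails of the resolvent

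Proposition 2.3 leaves a positive fraction of the vertices uncontrolled. The next lemma is the tool for controlling them.

**Lemma 3.1.** *Fix $\theta,\omega,D>0$ and $q\in(0,1/2]$. Let $n\le\log N$, and let $\Phi_1,\dots,\Phi_n$ be independent copies of a real random vector $\Phi$ with*
$$\mathbb P(\|\Phi\|<\theta)\le q,\qquad\|\mathbb E\,\Phi\Phi^{\mathsf T}\|\le N^{-\omega/2}.$$
*Then*
$$\mathbb P\Big(\exists\, c\in\mathbb R^n:\ \min_i|c_i|\ge1,\ \Big\|\sum_ic_i\Phi_i\Big\|\le\theta/5\Big)\le C(3q)^n+N^{-D}.$$

*Proof.* Condition on $J=\{i:\|\Phi_i\|\ge\theta\}$ and on the vectors with $i\notin J$. Let $V$ be the span of those vectors, and let $\Pi$ be the orthogonal projection onto $V^\perp$. Suppose $j=|J|\ge1$.

Take $\ell=\lceil j/q\rceil$ independent vectors $\Psi_1,\dots,\Psi_\ell$ with the law of $\Phi$ conditioned on $\|\Phi\|\ge\theta$, and define $Lc=\Pi\sum_i c_i\Psi_i$. Call a $j$-element set $S\subset\{1,\dots,\ell\}$ *dependent* if some $c$ supported on $S$, with $|c_i|\ge1$ on $S$, satisfies $\|Lc\|\le\theta/5$. All such sets have the same probability of being dependent. This probability bounds the conditional probability of the event in the lemma.

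*Step 1: $L$ has boundedly many small singular values.* Let $P_i$ be the orthogonal projection onto $V+\operatorname{span}(\Psi_1,\dots,\Psi_{i-1})$. Call $i$ *exceptional* if $\|P_i\Psi_i\|>N^{-\omega/8}$. Given the past, this has probability at most $2(n+\ell)N^{-\omega/4}$, by Markov's inequality. So for a constant $r=r(\omega,D)$, the probability of more than $r$ exceptional indices is at most
$$\big(2\ell(n+\ell)N^{-\omega/4}\big)^r\le N^{-D}.$$
Assume there are at most $r$ of them. The vectors $(1-P_i)\Psi_i$ are orthogonal to each other and to $V$. Hence, for $c$ supported on the nonexceptional indices,
$$\|Lc\|\ge\big(\theta-(1+\sqrt\ell)N^{-\omega/8}\big)\|c\|\ge\theta\|c\|/2.$$
So the right singular vectors of $L$ with singular value below $\theta/2$ span a space $\mathcal K$ of dimension at most $r$.

*Step 2: few sets are dependent.* If $c$ witnesses that $S$ is dependent, then $c$ is within distance $2/5$ of some $w\in\mathcal K$. Thus $|w_i|>1/2$ on $S$ and $|w_i|<1/2$ off $S$. The $2\ell$ hyperplanes $w_i=\pm1/2$ cut $\mathcal K$ into at most $(2\ell+1)^r$ regions, and the region containing $w$ determines $S$. So a given $S$ is dependent with probability at most
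$$(2\ell+1)^r\binom{\ell}{j}^{-1}+N^{-D}\le(2n/q+3)^rq^j+N^{-D}.$$

The last expression also bounds the conditional probability when $j=0$. Each value of $J$ has probability at most $q^{n-|J|}$. Summing over $J$ gives $(2n/q+3)^r(2q)^n+N^{-D}$. ∎

Put $n_*=\lfloor\log N/(4\log d)\rfloor$.

**Proposition 3.2.** *Fix $\omega$. Uniformly in $z\in\mathcal D_\omega$, $1\le n\le n_*$ and $a\in\mathbb R$, with $\delta=\delta_n(\operatorname{Re}z)$,*
$$\mathbb P\big(|G_{11}|>Cn^4\delta^{-2},\ \operatorname{Im}s>a\big)\le Ce^{-dn/20}\,\mathbb P\big(\operatorname{Im}s>a-N^{-\omega/2}\big)+CN^{-4}.$$

*Proof.* The expected number of $v$-vertex subtrees containing vertex 1 is at most $(3d)^v$, and $(3d)^{n_*}\le N^{1/2}$. So the probability that some connected set of $v\le n$ vertices containing 1 spans more than $v+3$ edges is at most $\sum_{v\le n}(3d)^v(v^2p)^5\le N^{-4}$. Discard this event, and also the event that Proposition 2.3 fails.

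*Step 1: a large entry forces a linear relation.* Suppose $|G_{11}|>Cn^4\delta^{-2}\ge 2/\delta$, and put $\psi=Ge_1/G_{11}$. Then
$$\psi_1=1,\qquad(H-z)\psi=e_1/G_{11},\qquad\eta\|\psi\|^2\le1/|G_{11}|.$$
For every connected $T\ni1$ with $|T|\le n$, the spectrum of $H_{TT}$ lies in $\mathcal S_n$. Therefore
$$\|H_{TT^c}\psi_{T^c}\|\ge\|(H_{TT}-z)\psi_T\|-|G_{11}|^{-1}\ge\delta/2.\tag{3.1}$$
Start from $\{1\}$ and repeatedly add an outside neighbour with the largest value of $|\psi_v|$. By (3.1), this reaches a connected set $T$ of size $n$.

One possibility is that

(i) more than $3dn$ edges join $T$ to $T^c$.

Otherwise at most $4dn$ edges meet $T$, and (3.1), applied at each step, gives $|\psi_v|\ge\delta/(8dn)$ for all $v\in T$. For $v\in T$ define the real vectors
$$h_v=(H_{yv})_{y\notin T},\qquad\Phi_v=(\operatorname{Im}G^{(T)})^{1/2}h_v.$$
Since $\psi_{T^c}=-G^{(T)}\sum_{v\in T}\psi_vh_v$, the Ward identity gives
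$$\Big\|\sum_{v\in T}\psi_v\Phi_v\Big\|^2=\eta\|\psi_{T^c}\|^2\le1/|G_{11}|.$$
A uniformly random phase $e^{i\alpha}$ satisfies $|\operatorname{Re}(e^{i\alpha}\psi_v)|\ge|\psi_v|/(2n)$ for all $v\in T$ with probability at least $1/2$. Fix such a phase, take real parts, and multiply by $16dn^2/\delta$. With $\theta=\sqrt{c_0}/4$ and $C$ large, we obtain the second possibility:

(ii) some real $c$ with $\min_{v\in T}|c_v|\ge1$ satisfies $\|\sum_{v\in T} c_v\Phi_v\|\le\theta/5$.

*Step 2: a fixed set $T$.* Let $\Omega_T$ be the event that $\operatorname{Im}s^{(T)}>a-n/(N\eta)$ and that at least $2N/3$ vertices $y$ have $\operatorname{Im}G^{(T)}_{yy}\ge c_0/2$. It depends only on the graph outside $T$. By (2.1) and Proposition 2.3, it holds on the event we are estimating. By (2.1) again,
$$\mathbb P(\Omega_T)\le\mathbb P(\operatorname{Im}s>a-N^{-\omega/2}).$$

Condition on the graph outside $T$ and assume $\Omega_T$. By Chernoff's bound, (i) has probability at most $e^{-dn}$. The $\Phi_v$ are independent and identically distributed, and
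$$\|\mathbb E\,\Phi_v\Phi_v^{\mathsf T}\|\le\frac{p+Np^2}{d\eta}\le N^{-\omega/2}.$$
Moreover $\|\Phi_v\|^2=\operatorname{Im}h_v^{\mathsf T}G^{(T)}h_v$. In Lemma 2.1 we have $\operatorname{Im}\Sigma\ge c_0/8$ with probability at least $1-e^{-d/16}$, and $Y\le N^{-\omega/4}$ with probability $1-o(1)$. Hence $\mathbb P(\|\Phi_v\|<\theta)\le2e^{-d/16}$. By Lemma 3.1, (ii) has probability at most $C(6e^{-d/16})^n+N^{-5}$.

*Step 3: union bound.* The events in Step 2 do not involve the edges inside $T$. Summing over $T$ and its possible spanning trees gives
$$(3d)^n\big(e^{-dn}+C(6e^{-d/16})^n+N^{-5}\big)\,\mathbb P(\operatorname{Im}s>a-N^{-\omega/2}).$$
This proves the claim, because $18d\,e^{-d/16}\le e^{-d/20}$ for large $d$. ∎

**Proof of Theorem 2.** Take $n=\lceil80(\log N)/d\rceil\le n_*$ and $\mathcal E_N=\{E:\delta_n(E)<5^{-n}\}$. This set has measure at most $2n^{10}(4/5)^n=O(N^{-10/d})$.

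Apply Proposition 3.2 with $a<0$ and $\eta=N^{-1+1/d}$, at every vertex and at every point $E$ of a $1/N$-net of $I\setminus\mathcal E_N$. With probability $1-O(N^{-2})$, all these diagonal entries are at most $Cn^425^n\le N^{258/d}$ in modulus. If the eigenvalue of $u$ is within $1/N$ of $E$, then
$$|u_x|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta)\le N^{-1+260/d}.$$

To count these eigenvalues, let $J$ be the set of points at distance at least $N^{-1/4}$ from $\mathcal E_N\cup I^c$. Since $|\mathcal S_n|\le N^{112/d}$, the set $I\setminus J$ has measure $o(1)$. Also
$$\frac1N\#\{i:\lambda_i\in I\setminus\mathcal E_N\}\ge\frac1\pi\int_J\operatorname{Im}s(E+iN^{-1/2})\,dE-O(N^{-1/4}).$$
Now use (2.3) and Proposition 2.3. ∎

**From now on, $E$ is a fixed nonresonant energy with $|E|<2-\kappa$.**

**Corollary 3.3.** *Fix $\omega$, and consider $z\in\mathcal D_\omega$ with $|\operatorname{Re}z-E|\le N^{-1/3}$.*

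*(a) Uniformly in such $z$, $\mathbb E|G_{11}(z)|^2\le C$.*

*(b) With probability $1-o(1)$, $c\le\operatorname{Im}s(z)\le C$ for all such $z$.*

*Proof.* For $n\le n_*$ we have $d^{-n}\ge N^{-1/4}$, so $\delta_n(\operatorname{Re}z)\ge cd^{-n}$. The threshold in Proposition 3.2 is therefore at most $Cd^{3n}$. For large $d$ we have $e^{-d/20}\le d^{-9}$ and $e^{-dn_*/20}\le N^{-4}$. Hence, for all $u\ge1$,
$$\mathbb P(|G_{11}|>u,\ \operatorname{Im}s>a)\le Cu^{-3}\,\mathbb P(\operatorname{Im}s>a-N^{-\omega/2})+CN^{-4}.$$
Since $|G_{11}|\le N$, taking $a<0$ and integrating proves (a).

Put $F(a)=\mathbb P(\operatorname{Im}s>a)$. Exchangeability of the vertices and the same tail bound give, for some constant $C_1\ge1$,
$$aF(a)\le\mathbb E[\operatorname{Im}G_{11};\ \operatorname{Im}s>a]\le C_1F(a-N^{-\omega/2})+CN^{-3}.$$
Iterating $\lfloor N^{\omega/2}\rfloor$ times from $a=2C_1+1$ gives $F(2C_1+1)\le CN^{-3}$. Take a union bound over a grid of mesh $1/N$, on whose cells $\operatorname{Im}s$ varies by at most a factor of two. This proves the upper bound in (b). The lower bound follows from (2.3) and Proposition 2.3. ∎

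## 4. The local density is deterministic

**Lemma 4.1.** *At most one probability measure $\nu$ on $\overline{\mathbb H}$ satisfies $\mathcal T_E\nu=\nu$ and $Q_E(\nu)\le C_0d^{-1/2}$.*

*Proof.* Let $\varrho(g,g')=|g-g'|/|g-\overline{g'}|\in[0,1]$, with $\varrho(g,g)=0$. On the open half-plane this is the pseudo-hyperbolic metric. It is invariant under $g\mapsto-1/(E+g)$ and under positive dilations. For $r<1$, the inequality $\varrho(g,g')\le r$ is equivalent to
$$|g-g'|\le2r(1-r^2)^{-1/2}\sqrt{\operatorname{Im}g\,\operatorname{Im}g'}.$$
By Cauchy–Schwarz, it follows that
$$\varrho\Big(\sum_i g_i,\sum_i g_i'\Big)\le\max_i\varrho(g_i,g_i').\tag{4.1}$$

Let $\nu,\nu'$ be two such measures. Applying the recursion to pairs, with a common $\mathcal N$, maps the compact convex set of their couplings continuously into itself. By the Schauder–Tychonoff theorem, some coupling is fixed. So we have inputs $(g_i,g_i')$, sums $(\Sigma,\Sigma')$, and an output $(g,g')$ with the same law as each input. Put $\varrho=\varrho(g,g')$ and $\alpha=\|\varrho\|_{L^2}$. We show that $\alpha=0$. Below, $o_d(1)$ tends to zero as $d\to\infty$, at a rate depending only on $\kappa$.

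Let $\mathcal B$ be the event that fewer than $d/4$ inputs have both coordinates within $c_0/2$ of $m$. Then $\mathbb P(\mathcal B)\le e^{-d/16}$. Adding an input cannot cause $\mathcal B$ to occur, so (4.1) and the Mecke formula give
$$\mathbb E[\varrho^2;\mathcal B]\le\mathbb E\Big[\sum_i\varrho(g_i,g_i')^2;\mathcal B\Big]\le de^{-d/16}\alpha^2.\tag{4.2}$$
Call a pair *large* if one of its coordinates exceeds $K$ in modulus. The output can be large only on $\mathcal B$. Let $U$ be the maximum of $\varrho(g_i,g_i')$ over the large inputs, or zero if there are none. Each input has the law of the output, so (4.2) gives
$$\mathbb EU^2\le d^2e^{-d/16}\alpha^2.$$

Let $\Delta=g-g'$ if the output is not large, and $\Delta=0$ otherwise. Define $\Delta_i$ likewise for the inputs. Put $S=d^{-1}\sum_i\Delta_i$ and $b=\mathbb E\Delta=\mathbb ES$. Since $|\Delta|\le2K\varrho$,
$$|b|\le2K\alpha,\qquad\|S-b\|_{L^2}\le2K\alpha/\sqrt d.$$

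Put $\Sigma''=\Sigma-S$. This sum uses $g_i$ for the large inputs and $g_i'$ for the others, so $\varrho(\Sigma'',\Sigma')\le U$. Off $\mathcal B$, all three sums have imaginary part at least $c_0/8$. There, with $g''=-1/(E+\Sigma'')$, we have
$$\varrho\le C_\kappa|S|+U,\qquad\Delta=gg''S+(g''-g'),\qquad|g''-g'|\le2KU.$$
The first relation and (4.2) give $\alpha\le C_\kappa|b|+o_d(1)\alpha$.

The third relation and the bounds on $Q_E$ give $\|(gg''-m^2)\mathbf 1_{\mathcal B^c}\|_{L^2}=o_d(1)$. The contributions of $\mathcal B$ to $\mathbb E\Delta$ and $\mathbb ES$ are $o_d(1)\alpha$, by Cauchy–Schwarz. Taking expectations in the second relation therefore gives $b=m^2b+o_d(1)\alpha$.

Since $|1-m^2|=2\operatorname{Im}m\ge2c_0$, we conclude that $\alpha\le o_d(1)\alpha$. So $\alpha=0$ for large $d$. ∎

**Proposition 4.2.** *The limit $m_*=\lim_{\eta\downarrow0}m_d(E+i\eta)$ exists, and $\operatorname{Im}m_*>0$. If $\eta_N\to0$ and $\eta_N\ge N^{-1+\omega}$ for some $\omega>0$, then $s(E+i\eta_N)\to m_*$ in probability.*

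*Proof.* Let $z_N=E+i\eta_N$. Consider any deterministic sequence of probability measures $\nu_N$ on $\overline{\mathbb H}$ with bounded second moments such that
$$\mathcal W(\nu_N,\mathcal T_{z_N}\nu_N)\to0,\qquad Q_{z_N}(\nu_N)\le C_0d^{-1/2}.$$
The sequence is tight, and each of its limit points satisfies the conditions of Lemma 4.1. So it converges to the unique such measure. Its means converge to the mean of that measure, which we call $m_*$.

By Lemma 2.2 and Proposition 2.3, the random measures $\nu(z_N)$ satisfy the two displayed conditions in probability. By Corollary 3.3(a), their second moments are bounded in probability. Hence the fixed point exists and $s(z_N)\to m_*$ in probability. By (2.3), $\operatorname{Im}m_*\ge c_0/2$.

Finally, let $\eta_k\downarrow0$ be arbitrary. We have $s(z)\to m_d(z)$ in probability for each fixed $z$. So we can choose $N_k\ge\eta_k^{-2}$ such that $s(E+i\eta_k)-m_d(E+i\eta_k)\to0$ in probability along $N=N_k$. By what was just proved, $m_d(E+i\eta_k)\to m_*$. ∎

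## 5. Trees that act as weak edges

A *link* is a finite tree $\Gamma$ with two nonadjacent marked vertices, its *terminals*. The other vertices form its *interior*. Let $H^\circ$ be the interior block of $A_\Gamma/\sqrt d$, and let $L$ be the block joining the interior to the terminals. Suppose the terminals are identified with two vertices of another graph. Eliminating the interior by Schur's formula then adds to that graph's matrix the $2\times2$ block
$$B_\Gamma(z)=L^{\mathsf T}(z-H^\circ)^{-1}L.$$

**Lemma 5.1.** *There is $C=C(d,E)$ with the following property. For every $\varepsilon\in(0,1/2)$ there are links $\Gamma_\pm$, with at most $C\log(1/\varepsilon)$ vertices and degrees at most $C$, and numbers $\varepsilon_\pm\in[\varepsilon/C,\varepsilon]$, such that*
$$\Big\|B_{\Gamma_\pm}(E)\mp\varepsilon_\pm\begin{pmatrix}0&1\\1&0\end{pmatrix}\Big\|\le\varepsilon^3 .$$

*Proof.* The number $\lambda=\sqrt d\,E$ is not an eigenvalue of any finite forest. In particular, $\lambda\ne0$. For a forest $F$ with one root in each component, put
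$$\phi(F)=\sum_{\text{roots }o}(\lambda-A_F)^{-1}_{oo}.$$
This is additive under disjoint unions. If $F^+$ is obtained by joining all roots of $F$ to a new root, then $\phi(F^+)=1/(\lambda-\phi(F))$.

A single vertex has value $1/\lambda$. A star with $k$ leaves has value $\lambda/(\lambda^2-k)$, which for large $k$ is small and of the opposite sign. Hence the values of $\phi$ are dense in $\mathbb R$.

Let $J=[-|\lambda|-4,|\lambda|+4]$. By compactness, there is a finite family of forests such that each $y\in J$ satisfies $y-\phi(F)\in[1/4,1/3]$ for some member $F$. Then $y'=\lambda-1/(y-\phi(F))$ lies in $J$, and $\lambda-y'\in[3,4]$. If $|\phi(F')-y'|\le1$, then
$$|\phi(F\sqcup F'^+)-y|=\Big|\frac1{\lambda-\phi(F')}-\frac1{\lambda-y'}\Big|\le\frac16|\phi(F')-y'|.$$
By induction, each $y\in J$ is within $6^{-j}$ of the value of a forest with $O(j+1)$ vertices, bounded degrees and boundedly many roots.

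Fix a forest $F_0$ with $\beta=\phi(F_0)-\lambda\ge4$. Take a path on $\ell\ge2$ vertices, with adjacency matrix $P_\ell$. Join each of its vertices to the roots of its own copy of $F_0$. For the resulting tree, the restriction of $(\lambda-A)^{-1}$ to the path is $-(\beta+P_\ell)^{-1}$.

The corner entry of this matrix is $(-1)^\ell/D_\ell$, where $D_\ell=\det(\beta+P_\ell)$. The recursion $D_{\ell+1}=\beta D_\ell-D_{\ell-1}$ gives $\beta-1\le D_{\ell+1}/D_\ell\le\beta$. The first and last diagonal entries have a common value $a_\ell\in[-1/2,1/2]$.

Join one terminal to each end of the path. Join each terminal also to the roots of its own copy of a forest whose value is within $\varepsilon^3$ of $-a_\ell$. Then $\sqrt d\,B_\Gamma(E)$ has off-diagonal entries $(-1)^\ell/D_\ell$ and diagonal entries of modulus at most $\varepsilon^3$. The two smallest values of $\ell\ge2$ with $D_\ell\ge1/\varepsilon$ give the two links. ∎

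To *plant* a link in a graph is to add its interior as new vertices and identify its terminals with a uniformly random ordered pair of distinct old vertices. We also allow planting an isolated vertex, viewed as a tree with one interior vertex and no terminals.

**Lemma 5.2.** *Let $\Gamma$ be a link or an isolated vertex, with $n\le\log N$ interior vertices and degrees at most $\Delta$. Suppose $d/2\le Np\le2d$. As unlabelled graphs, $\mathbb G(N,p)$ and $\mathbb G(N-n,p)$ with $\Gamma$ planted are within total variation distance $C^nN^{-1/2}$, where $C=C(d,\Delta)$.*

*Proof.* For an injection $\iota$ of the vertices of $\Gamma$ into $\{1,\dots,N\}$, let $\mathcal A_\iota$ be the event that the edges meeting the image of the interior are exactly those of $\iota(\Gamma)$. Put $\mathcal Z=\sum_\iota\mathbf 1_{\mathcal A_\iota}$. After uniform relabelling, the planted graph is $\mathbb G(N,p)$ conditioned on $\mathcal A_\iota$ for a uniform $\iota$. Its density with respect to $\mathbb G(N,p)$ is therefore $\mathcal Z/\mathbb E\mathcal Z$. We have
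$$\mathbb E\mathcal Z\ge(N/2)^{|\Gamma|}p^{|\Gamma|-1}(1-p)^{nN}\ge NC^{-n}.$$

If $\iota$ and $\iota'$ have disjoint images, then $\mathbb P(\mathcal A_\iota\cap\mathcal A_{\iota'})=(1-p)^{-n^2}\mathbb P(\mathcal A_\iota)^2$. Given $\mathcal A_\iota$, the edges are independent and every expected degree is at most $\Delta+2d$. So the conditional expected number of embeddings of the tree $\Gamma$ that meet $\iota(\Gamma)$ is at most $(n+2)^2(\Delta+2d)^{n+1}$.

Hence $\operatorname{Var}(\mathcal Z/\mathbb E\mathcal Z)\le C^n/N$. The claim follows by Cauchy–Schwarz. ∎

## 6. Proof of Theorem 1

Let $W$ denote a GOE matrix with $\mathbb EW_{xy}^2=(1+\delta_{xy})/N$. We use the following result.

**Theorem (Landon, Sosoe and Yau [LSY, Theorem 2.2]).** *Fix $\sigma,c,C>0$. Let $N^{-1+\sigma}\le\eta_*\le N^{-\sigma}$, $r\le N^{-\sigma}$ and $N^\sigma\eta_*\le t\le N^{-\sigma}r^2$. Let $H$ be a deterministic real symmetric $N\times N$ matrix with $\|H\|\le N^C$ and*
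$$c\le\operatorname{Im}s(E'+i\eta)\le C\qquad\text{for }|E'-E|\le r,\quad\eta_*\le\eta\le10.$$
*Let $w_t(z)$ be the unique solution in the upper half-plane of $w=s(z+tw)$, and put $\rho_{{\rm fc},t}=\pi^{-1}\operatorname{Im}w_t(E+i0)$. Then the correlation functions of the points $N\rho_{{\rm fc},t}\,(\lambda_i(H+\sqrt tW)-E)$, tested against $C_c^\infty$ functions, converge to those of $\mathrm{Sine}_1$.*

The statement in [LSY] concerns diagonal matrices and a window centred at zero, and compares with the GOE. The form above follows by orthogonal invariance, a shift, and the classical GOE limit. The counting variables of $\mathrm{Sine}_1$ have exponential moments, so the point processes also converge in law.

### Step 1: planting

In this section $\widetilde N$ denotes the number of vertices in Theorem 1, and $\widetilde H$ the corresponding matrix. Fix $\omega>0$, small in terms of $d$ and $E$. The implicit constant in an exponent $O(\omega)$ depends only on $d$ and $E$. Put
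$$\varepsilon=\widetilde N^{-50\omega},\qquad M=\lfloor\widetilde N^{101\omega}\rfloor.$$
Take $\Gamma_\pm$ from Lemma 5.1. Pad the smaller interior with isolated vertices, so that both have the same size $n=O(\omega\log\widetilde N)$. Put $N=\widetilde N-Mn\sim\widetilde N$, and let $H$ be the rescaled adjacency matrix of $\mathbb G(N,p)$.

Independently for $k=1,\dots,M$, choose independent uniform vertices $x_k,y_k\in\{1,\dots,N\}$ and an independent variable $\xi_k\in\{\varepsilon_+,-\varepsilon_-\}$ of mean zero. Then $\mathbb E\xi_k^2=\varepsilon_+\varepsilon_-$. Attach at $(x_k,y_k)$ the padded link corresponding to the sign of $\xi_k$. Call the resulting rescaled adjacency matrix $\widehat H$.

Condition on the signs and apply Lemma 5.2 at most $Mn$ times. The total error is $N^{-1/2+O(\omega)}$. In the successive plantings, as in the construction of $\widehat H$, all terminals are distinct vertices of the original graph with probability $1-O(M^2n/N)$. Hence
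$$\text{the spectra of $\widetilde H$ and $\widehat H$ are within total variation distance $o(1)$.}\tag{6.1}$$

With independent GOE matrices $W_k$, define
$$V_k=\xi_k(e_{x_k}e_{y_k}^{\mathsf T}+e_{y_k}e_{x_k}^{\mathsf T}),\qquad V_k'=\sqrt{2\varepsilon_+\varepsilon_-/N}\;W_k.$$
Both are centred, and they have exactly the same covariance. Indeed, for every real symmetric $S$,
$$\mathbb E(\operatorname{tr}V_kS)^2=4\varepsilon_+\varepsilon_-N^{-2}\operatorname{tr}S^2=\mathbb E(\operatorname{tr}V_k'S)^2.$$
The sum $\sum_kV_k'$ has the law of $\sqrt t\,W$, where $t=2M\varepsilon_+\varepsilon_-/N\asymp N^{-1+\omega}$.

### Step 2: the Gaussian model

By Corollary 3.3(b), with probability $1-o(1)$ the matrix $H$ satisfies the hypotheses of the theorem above, with $\eta_*=N^{-1+\omega/2}$, $r=N^{-1/3}$ and $\sigma=\omega/4$.

The functions $w\mapsto s(E+tw)$ map the upper half-plane to itself. By Proposition 4.2, they converge in probability to $m_*$ at each point of the positive imaginary axis. By Vitali's theorem, they converge locally uniformly in probability.

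Fix a small disc around $m_*$. By Rouché's theorem, with probability $1-o(1)$ the equation $w=s(E+i\tau+tw)$ has a solution in this disc for all small $\tau>0$. Thus $\rho_{{\rm fc},t}\to\rho_d(E)$ in probability. Conditioning on $H$, we obtain
$$\sum_i\delta_{N\rho_d(E)(\lambda_i(H+\sqrt tW)-E)}\Longrightarrow\mathrm{Sine}_1.\tag{6.2}$$

### Step 3: the perturbations are small relative to the resolvent

Put $\eta_0=N^{-1+3\omega}$, $z_0=E+i\eta_0$ and $R=|H-z_0|^{-1}$. By the spectral theorem,
$$R_{xx}\le1+4\sum_{j\ge0:\ 2^j\eta_0\le2}\operatorname{Im}G_{xx}(E+i2^j\eta_0).$$
Corollary 3.3(a) gives $\mathbb ER_{xx}^2\le C\log^2N$. So $N^{-1}\sum_xR_{xx}^2\le\log^3N$ with probability $1-o(1)$. In Steps 3–5 we condition on such an $H$.

Write $\lesssim$ for an inequality up to a constant times a power of $\log N$, and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Then
$$\operatorname{tr}R\lesssim N,\qquad\|R\|\le\eta_0^{-1},\qquad\|R\|_2^2\le\eta_0^{-1}\operatorname{tr}R\le N^2.\tag{6.3}$$
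Put $Y_k=R^{1/2}V_kR^{1/2}$ and $Z=\sum_kY_k$. Define $Y_k'$ and $Z'$ likewise from $V_k'$. We have $\|Y_k\|_2\le2\varepsilon(R_{x_kx_k}R_{y_ky_k})^{1/2}$, and $Y_k'$ is Gaussian with the same covariance as $Y_k$. Hence
$$\mathbb E\|Y_k\|_2^4+\mathbb E\|Y'_k\|_2^4\lesssim\varepsilon^4.\tag{6.4}$$
A direct computation gives
$$\mathbb EY_k^2=2\varepsilon_+\varepsilon_-N^{-2}\big((\operatorname{tr}R)R+R^2\big)\le4\varepsilon^2N^{-2}(\operatorname{tr}R)R.$$
Expanding the fourth power and using $\operatorname{tr}Y_1Y_2Y_1Y_2\le\operatorname{tr}Y_1^2Y_2^2$, we get
$$\mathbb E\operatorname{tr}Z^4\le M\,\mathbb E\|Y_1\|_2^4+3M^2\operatorname{tr}\big[(\mathbb EY_1^2)^2\big]\lesssim M\varepsilon^4+\frac{M^2\varepsilon^4}{N\eta_0}\lesssim N^{-\omega}.\tag{6.5}$$
The same bound holds for $Z'$.

For real symmetric $S$, put $H_S=H+R^{-1/2}SR^{-1/2}$. Thus $H_Z=H+\sum_kV_k$ and $H_{Z'}=H+\sum_kV_k'$. We have
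$$(H_S-z)^{-1}=R^{1/2}\mathsf K_S(z)R^{1/2},\qquad\mathsf K_S(z)=((H-z)R+S)^{-1}.$$
Suppose $\|S\|\le1/2$. Since $(H-z_0)R$ is unitary, the matrix $\mathsf K_0=\mathsf K_S(z_0)$ has norm at most 2. The resolvent identity gives
$$\mathsf K_S(z)=\mathsf K_0+(z-z_0)\mathsf K_0R\mathsf K_0+(z-z_0)^2\mathsf K_0R^{1/2}(H_S-z)^{-1}R^{1/2}\mathsf K_0.$$
Consequently,
$$\|\mathsf K_S(z)\|\le\Lambda:=26N^{7\omega}\qquad\text{if }\|S\|\le\tfrac12,\quad|z-E|\le\eta_0,\quad\operatorname{Im}z=N^{-1-4\omega}.\tag{6.6}$$

### Step 4: replacing the weak edges by Gaussians

Fix a real $f\in C_c^\infty(\mathbb R)$. Put $\zeta=N^{-4\omega}$ and $z_u=E+(u+i\zeta)/N$. For a real symmetric matrix $\mathsf H$ of any size, define
$$X(\mathsf H)=\frac1{\pi N}\int f(u)\operatorname{Im}\operatorname{tr}(\mathsf H-z_u)^{-1}\,du.$$
For $j\ge1$, the $j$-th derivative of $S\mapsto N^{-1}\operatorname{tr}(H_S-z_u)^{-1}$ in a direction $Y$ is
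$$(-1)^jj!\,N^{-1}\operatorname{tr}\big[R(\mathsf K_SY)^j\mathsf K_S\big].$$
If $\|S\|\le1/2$ and $u\in\operatorname{supp}f$, then by (6.3) and (6.6) its modulus is at most $j!\,\Lambda^{j+1}\|Y\|_2^j$.

Let $\chi$ be a smooth cutoff that equals 1 near zero and vanishes on $[1/16,\infty)$. Put
$$\mathcal F(S)=\chi(\operatorname{tr}S^4)\,e^{iX(H_S)}.$$
On the support of the cutoff we have $\|S\|\le1/2$, and by Hölder's inequality the $j$-th derivative of $\operatorname{tr}S^4$ is $O(\|Y\|_2^j)$. So the third derivative of $\mathcal F$ in the direction $Y$ is everywhere at most $C\Lambda^6\|Y\|_2^3$ in modulus.

Following Lindeberg, replace the $Y_k$ by the $Y_k'$ one at a time. The Taylor terms of order at most two have equal expectations. By (6.4),
$$|\mathbb E\mathcal F(Z)-\mathbb E\mathcal F(Z')|\lesssim M\Lambda^6\varepsilon^3\lesssim N^{(101+42-150)\omega}=N^{-7\omega}.$$
By (6.5), the cutoff can be removed:
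$$\mathbb Ee^{iX(H_Z)}-\mathbb Ee^{iX(H_{Z'})}\to0.\tag{6.7}$$

### Step 5: eliminating the interiors

With probability $1-o(1)$, the terminals are distinct, $\|Z\|\le1/2$, and
$$\Theta:=\sum_k(R_{x_kx_k}+R_{y_ky_k})\le MN^\omega.$$
Assume this, and let $z=z_u$ with $u\in\operatorname{supp}f$.

Let $G^\circ$ be the resolvent of the union of all the interiors. Its components are trees with at most $n$ vertices. By nonresonance, $\|G^\circ\|\le Cd^n=N^{O(\omega)}$, both at $z$ and at $E$. Hence
$$\|B_{\Gamma_\pm}(z)-B_{\Gamma_\pm}(E)\|\le N^{-1+O(\omega)}\le\varepsilon^3.$$
By Schur's formula and Lemma 5.1, the block of $(\widehat H-z)^{-1}$ on the original $N$ vertices is $R^{1/2}\widehat{\mathsf K}R^{1/2}$, where
$$\widehat{\mathsf K}=(\mathsf K_Z(z)^{-1}+\mathcal R)^{-1},\qquad\|\mathcal R\|_2\le C\varepsilon^3\Theta\le CN^{-48\omega}.$$
By (6.6), we get $\|\widehat{\mathsf K}\|\le2\Lambda$ and $\|\widehat{\mathsf K}-\mathsf K_Z\|_2\le2\Lambda^2\|\mathcal R\|_2=o(1)$. By (6.3), the trace of this block is $\operatorname{tr}(H_Z-z)^{-1}+o(N)$.

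Let $L$ now denote the block of $\widehat H$ joining the interiors to the original vertices. It has bounded norm, and only its columns at terminals are nonzero. So $\|LR^{1/2}\|_2^2\le C\Theta$. The interior block of $(\widehat H-z)^{-1}$ is
$$G^\circ+G^\circ LR^{1/2}\widehat{\mathsf K}R^{1/2}L^{\mathsf T}G^\circ.$$
Its trace has modulus at most $Mn\|G^\circ\|+C\Lambda\|G^\circ\|^2\Theta=N^{O(\omega)}=o(N)$. Therefore
$$X(\widehat H)-X(H_Z)\to0\quad\text{in probability}.\tag{6.8}$$

### Step 6: conclusion

Let $\Xi(\mathsf H)=\sum_if(N(\lambda_i(\mathsf H)-E))$. The quantity $X(\mathsf H)$ is the same sum with $f$ replaced by its convolution with the Poisson kernel of width $\zeta$. That convolution differs from $f(u)$ by at most $C\zeta/(1+u^2)$. Since $\eta\operatorname{Im}\operatorname{tr}(\mathsf H-E-i\eta)^{-1}$ is increasing in $\eta$,
$$|X(\mathsf H)-\Xi(\mathsf H)|\le\frac{C\zeta}N\operatorname{Im}\operatorname{tr}(\mathsf H-E-i/N)^{-1}\le\frac{CN^{-\omega}}N\operatorname{Im}\operatorname{tr}(\mathsf H-z_0)^{-1}.$$
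For $\mathsf H=\widetilde H$, this tends to zero in probability by Corollary 3.3. For $\mathsf H=H_{Z'}$, it does so because the last trace has modulus at most $2\operatorname{tr}R\lesssim N$ when $\|Z'\|\le1/2$.

Combining this with (6.1), (6.7) and (6.8), we obtain
$$\mathbb Ee^{i\Xi(\widetilde H)}-\mathbb Ee^{i\Xi(H+\sqrt tW)}\to0\qquad\text{for every real }f\in C_c^\infty(\mathbb R).$$
Together with (6.2) and $N/\widetilde N\to1$, this gives the convergence in Theorem 1. The existence and positivity of $\rho_d(E)$ were proved in Proposition 4.2. ∎
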